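# Interior local hot spots in three-dimensional convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct centrally symmetric convex bodies in $\mathbb R^3$ whose first nonconstant Neumann eigenfunction has arbitrarily many interior local maxima, and whose nodal set is not a graph in any direction. Thus the strong form of the hot spots conjecture (no interior critical points), recently proved in the plane, fails for convex domains in every dimension $n\ge3$. Jerison's monotonicity and nodal graph conjectures also fail in every dimension $n\ge3$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded convex domain and $\mu(\Omega)$ its least positive Neumann eigenvalue. We call a corresponding eigenfunction $u$ a *first eigenfunction*. Rauch's hot spots conjecture [3] says that $u$ attains its extrema on $\partial\Omega$. We consider three related statements.

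- **(C)** *Strong hot spots property.* The function $u$ has no critical point in $\Omega$.
- **(M)** *Jerison's version of the hot spots conjecture* [8, Conjecture 2.1]. If $\Omega=-\Omega$, then $\partial_eu>0$ in $\Omega$ for some direction $e$.
- **(G)** *Jerison's nodal conjecture* [8, Conjecture 2.2]. If $\Omega=-\Omega$, then $\{u=0\}$ is the intersection of $\Omega$ with a Lipschitz graph, with constant depending only on $n$.

**Previous results.** In the plane, Jerison and Nadirashvili [9] proved (M) for convex domains with two axes of symmetry. Atar and Burdzy [1] proved monotonicity on lip domains, and Judge and Mondal [10] proved (C) for triangles. In 2026, OpenAI [17] proved (C) for all smooth simply connected planar domains. Li [15] extended this to a class containing all convex planar domains.

In higher dimensions, hot spots theorems are known for special classes [4, 12, 13]. De Dios Pont [6] constructed symmetric convex domains with an interior global maximum. They refute (C) and (M) in all sufficiently large dimensions, with a threshold that is not computed. In dimension three, Atar and Burdzy [2] recently found a starlike, nonconvex counterexample to Rauch's conjecture. To my knowledge, (C) and (M) were open for convex domains in $\mathbb R^3$, and no counterexample to (G) was known in any dimension.

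**Theorem 1.** For every $N\geq 1$ there is a bounded convex domain $\Omega=-\Omega\subset\mathbb R^3$, arbitrarily close to a cube, such that $\mu(\Omega)$ is simple and its eigenfunction $u$ has the following properties.

(a) The function $u$ has at least $N$ nondegenerate local maxima and $N$ nondegenerate local minima in the interior of $\Omega$.

(b) For every unit vector $e$, the derivative $\partial_eu$ takes both positive and negative values on $\Omega\cap\{u=0\}$.

These properties persist under small convex perturbations in the Hausdorff metric. In particular, $\Omega$ may be a polytope, or may be smooth with positive curvature.

**Corollary 2.** Statements (C), (M) and (G) are false in every dimension $n\ge3$. Statement (G) is false even with "continuous" in place of "Lipschitz". By [15, 17], (C) holds for all bounded convex domains in $\mathbb R^n$ if and only if $n\le2$.

The extrema in (a) are local. We do not decide whether the global maximum can be interior in a convex domain in $\mathbb R^3$.

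**Method.** Our approach has some features in common with Schrecker's analysis of oblique derivative problems on cones [19]. There the behaviour at the vertex is decided by axisymmetric Legendre modes whose exponents depend on the angles. Small changes of the boundary operator are absorbed in norms weighted at the vertex.

We work at a point of an edge. If the dihedral angle $\alpha$ is acute, the first non-axisymmetric exponent $\pi/\alpha$ exceeds $2$. Every eigenfunction is then axisymmetric about the edge to second order. We tune its Legendre coefficients so that
$$u\approx c\,(1-\mu z^2/2),$$
where $z$ runs along the edge. This model is maximal on a whole cross-section of the wedge. A small convex cut, which becomes a slightly oblique boundary condition on a fixed domain, then selects an interior point of that cross-section.

The weighted estimate in §4 is of Kondrat'ev type [14] and is proved by Simon's scaling method [20]. The perturbation in §5 is related to de Dios Pont's perturbation of a rectangle [6].

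## 2. Preliminaries

Neumann conditions are understood weakly. We use two standard facts.

**(F1)** If bounded convex domains converge in the Hausdorff metric to a convex domain $\Omega$, then all their Neumann eigenvalues converge. If $\mu(\Omega)$ is simple, the suitably normalized first eigenfunctions, extended by zero, converge in $L^2$ and hence in $C^\infty_{\rm loc}(\Omega)$. See [5] and [7, §2.3].

**(F2)** On a Lipschitz graph domain $K\subset\mathbb R^3$, flattening and even reflection turn the Neumann Laplacian into a uniformly elliptic divergence-form operator on $\mathbb R^3$. By [16], there is therefore a Neumann function $\mathcal N(X,Y)$ on $\overline K\times\overline K$, continuous off the diagonal, with
$$0<\mathcal N\le \frac{C}{|X-Y|},\qquad \int_K\nabla\mathcal N(\cdot,Y)\cdot\nabla\phi=\phi(Y)\quad(\phi\in C_c^\infty(\mathbb R^3)).$$
The functions $\mathcal N(\cdot,Y)$ are locally bounded in $W^{1,4/3}$. These bounds are uniform over domains with a given Lipschitz constant.

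Write $X=(x,y,z)$ and $(x,y)=(r\cos\theta,r\sin\theta)$. Put
$$\|v\|_R=\Big(R^{-3}\int_{B_R}|v|^2\Big)^{1/2},\qquad [v]_R=\|v\|_R+R\|\nabla v\|_R,$$
where the integrals are restricted to the domain of $v$.

For $\pi/3<\alpha\le\pi/2$ let
$$W=\{|\theta|<\alpha/2\}=\{x>\tau|y|\}\subset\mathbb R^3,\qquad \tau=\cot(\alpha/2),\qquad \nu=\pi/\alpha .$$
By separation of variables, the Neumann eigenfunctions of $W\cap S^2$ extend to homogeneous harmonic functions of degrees
$$j\nu+k,\qquad j,k=0,1,2,\dots,\tag{1}$$
with parity $(-1)^j$ in $y$ and $(-1)^k$ in $z$. The axisymmetric ones are those with $j=0$, namely the Legendre modes $Z_k=|X|^kP_k(z/|X|)$. In particular,
$$Z_2=z^2-\tfrac12r^2,\qquad Z_4=z^4-3z^2r^2+\tfrac38r^4 .$$

Suppose $u\in H^1(W\cap B_s)$ solves $\Delta u+\mu u=0$ with the Neumann condition on $\partial W$, and $0<\mu s^2\le1$. In the expansion of $u$, the mode of degree $\gamma$ has a radial Bessel factor lying between $\frac12|X|^\gamma$ and $|X|^\gamma$. The $\theta$-average of $u$ has the form
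$$c(1-\tfrac12\mu z^2)+bz+aZ_2+O(|X|^3).$$
We call $(c,b,a)$ the *edge coefficients* of $u$. They are linear combinations of $\int_{W\cap B_s}uZ_k$, $k=0,1,2$, with coefficients continuous in $(\alpha,\mu)$.

If $\alpha=\pi/2$, then $u$ is smooth by reflection, and
$$(c,b,a)=\big(u,\ u_z,\ \tfrac12(u_{zz}+\mu u)\big)(0).\tag{2}$$
If $\alpha<\pi/2$, then $2<\nu<3$, and Parseval's identity gives
$$\|u-c(1-\tfrac12\mu z^2)-bz-aZ_2\|_t=O(t^\nu)\qquad(t\to0).\tag{3}$$

## 3. A planar function with an interior local maximum

In §§3–4 we fix $\alpha\in(\pi/3,\pi/2)$ and put $m=2\nu\in(4,6)$. Define the blunted sector and the blunted wedge by
$$h(y)=\max(1,\tau|y|),\qquad D=\{(x,y):x>h(y)\},\qquad K=D\times\mathbb R .$$
For $r\ge2$, the domain $D$ coincides with the sector. Let $o=(1,0)\in\partial D$.

**The Neumann function with pole $o$.** The map $\zeta=(x+iy)^\nu$ sends $D$ onto the right half-plane with a bounded set removed. Let $H$ map this image conformally onto the right half-plane, with $H(1)=0$ and $H(\zeta)\sim\zeta$ at infinity. By symmetry and Schwarz reflection, $H$ is odd near infinity and has real coefficients:
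$$H(\zeta)=\zeta-\kappa_0\zeta^{-1}+O(\zeta^{-3}).$$

The bounded harmonic function $\operatorname{Re}(\zeta-H)$ has boundary values $\operatorname{Re}\zeta\ge0$, not all zero. Hopf's lemma in the variable $1/\zeta$ gives $\kappa_0>0$. This is the familiar positivity of half-plane capacity.

The function $J=\nu^{-1}\log|H((x+iy)^\nu)|$ is even in $y$ and satisfies
$$\int_D\nabla J\cdot\nabla\phi=-\alpha\,\phi(o),\qquad J=\log r-\frac{\kappa_0}{\nu}r^{-m}\cos m\theta+O(r^{-2m}).\tag{4}$$

**Lemma 3.** There are $T,S,G\in H^1_{\rm loc}(\overline D)$, even in $y$ and satisfying the Neumann condition, with
$$\Delta T=1,\qquad\Delta S=T,\qquad\Delta G=J .$$
As $r\to\infty$ they have the following expansions, which may be differentiated:
$$
\begin{aligned}
T&=\tfrac14r^2+O(\log r),& T_{\theta\theta}&=O(r^{-m}),\\
S&=\tfrac1{64}r^4+O(r^2\log r),& S_{\theta\theta}&=O(r^{2-m}),\\
G&=\tfrac14r^2(\log r-1)+O(\log r),& G_{\theta\theta}&=-\kappa_1r^{2-m}\cos m\theta+O(r^{-m}).
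\end{aligned}
$$
Here $\kappa_1>0$. For large $R_0$, the function
$$g=G-8R_0^{-2}S+(\tfrac32-\log R_0)\,T$$
has a nondegenerate local maximum in $D$.

*Proof.* Let $f\in L^2_{\rm loc}(\overline D)$ be even. Suppose $v_0$ is an even solution of $\Delta v_0=f$ for large $r$, with the Neumann condition on the two sides. Take a radial cutoff $\chi$ equal to $1$ near infinity. Choose $c_1$ so that the compactly supported function $f-\Delta(\chi(v_0+c_1\log r))$ has integral zero.

By Lax–Milgram, the Neumann problem with this right side has a solution of finite Dirichlet integral. Expanding it in a Fourier series, we obtain an even Neumann solution of $\Delta v=f$ on $D$ such that, for large $r$,
$$v=v_0+c_0+c_1\log r+\sum_{j\ge1}d_jr^{-jm}\cos jm\theta .$$

Apply this to $f=1,T,J$. In each case $v_0$ is found term by term, using
$$\Delta\big(\tfrac14r^2(\log r-1)\big)=\log r,\qquad \Delta(r^{2-jm}\cos jm\theta)=4(1-jm)r^{-jm}\cos jm\theta .$$
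This gives the expansions, with $\kappa_1=\kappa_0m^2/(4\nu(m-1))$.

Along $\theta=0$, as $R_0\to\infty$,
$$R_0^{-2}g(R_0s,0)\longrightarrow \tfrac14s^2\log s+\tfrac18(s^2-s^4)$$
in $C^2$ near $s=1$. At $s=1$ the limit has first derivative $0$ and second derivative $-\frac12$. Thus $g_r=0$ and $g_{rr}<0$ at a point with $\theta=0$ and $r=R_0(1+o(1))$. At that point $g_\theta=g_{r\theta}=0$ by symmetry, and
$$g_{\theta\theta}=-\kappa_1r^{2-m}+O(R_0^{-m}\log R_0)<0.\qquad\square$$

## 4. Linear theory on the blunted wedge

Write $K_R=K\cap B_R$. The functions
$$\Psi_0=1,\quad\Psi_1=z,\quad\Psi_2=z^2-2T,\quad\Psi_4=z^4-12z^2T+24S$$
are harmonic on $K$ and satisfy the Neumann condition. They obey $[\Psi_k]_R\le CR^k$ for $R\ge2$, and $R^{-k}\Psi_k(R\,\cdot)\to Z_k$ in $L^2_{\rm loc}$ as $R\to\infty$.

We treat two cases together.

- **Case A:** $I=\{0,1,2\}$ and $2<\beta_1\le\beta_2<\nu$.
- **Case B:** $I=\{0,2,4\}$ and $4<\beta_1\le\beta_2<2\nu$, and all solutions are even in $y$ and in $z$.

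In both cases, no degree (1) of the permitted parity lies in $[\beta_1,\beta_2]$. Let $\mathcal H=\operatorname{span}\{\Psi_k:k\in I\}$.

**Lemma 4.** If $v\in H^1_{\rm loc}(\overline K)$ is Neumann harmonic and $\|v\|_R=O(R^{\beta_2})$, then $v\in\mathcal H$.

*Proof.* Difference quotients and Caccioppoli's inequality show that $\partial_z^kv$ is Neumann harmonic, with $\|\partial_z^kv\|_R=O(R^{\beta_2-k})$. It therefore vanishes for large $k$, so $v=\sum_{k\le d}v_k(x,y)z^k$.

The top coefficient $v_d$ is Neumann harmonic on $D$. In its Fourier series for $r>2$, the growing terms $r^{j\nu}$ are excluded by growth and parity. The term $\log r$ is excluded because the total flux is zero. Integration by parts then gives $\nabla v_d=0$.

If $v_d\ne0$, then $d\le\beta_2$, and so $d\in I$. Subtract $v_d\Psi_d$ and repeat. $\square$

**Lemma 5.** Let $\omega(R)=k_1R^{\beta_1}+k_2R^{\beta_2}$, with $k_1,k_2\ge0$ not both zero, and let $L\ge2$. Suppose $w\in H^1(K_L)$ is orthogonal to $\mathcal H$ in $L^2(K_2)$ and
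$$\int_K\nabla w\cdot\nabla\phi=\int_K(E\cdot\nabla\phi+f\phi)\qquad(\phi\in C_c^\infty(B_L)).$$
Then, with $C=C(\alpha,\beta_1,\beta_2)$,
$$\sup_{2\le R\le L}\frac{[w]_R}{\omega(R)}\le C\left(\frac{[w]_L}{\omega(L)}+\sup_{2\le R\le L}\frac{R\|E\|_R+R^2\|f\|_R}{\omega(R)}\right).$$

*Proof.* Otherwise there are data for which the left side equals $1$, attained at $R_j$, while the parenthesis tends to $0$. Since
$$\frac{[w]_R}{\omega(R)}\le (L/R)^{3/2+\beta_2}\frac{[w]_L}{\omega(L)},$$
we have $L_j/R_j\to\infty$. The functions $v_j=w_j(R_j\,\cdot)/\omega_j(R_j)$ satisfy
$$[v_j]_1=1,\qquad [v_j]_t\le\max(t^{\beta_1},t^{\beta_2})\quad(2/R_j\le t\le L_j/R_j),$$
and their right sides tend to zero in $L^2_{\rm loc}$. Caccioppoli's inequality bounds $\|v_j\|_2$ from below.

The domains $K/R_j$ are uniformly Lipschitz graph domains. After flattening, Rellich's theorem gives a subsequence converging to a nonzero Neumann harmonic function $v$ on the limit domain.

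If $R_j$ stays bounded, a dilate of $v$ belongs to $\mathcal H$ by Lemma 4. It is also orthogonal to $\mathcal H$, a contradiction.

If $R_j\to\infty$, then $v$ is defined on $W$ and $\|v\|_t\le\max(t^{\beta_1},t^{\beta_2})$ for all $t>0$. Every mode of $v$ must then have degree in $[\beta_1,\beta_2]$. Hence $v=0$, again a contradiction. $\square$

From now on, $\Pi v$ denotes the element of $\operatorname{span}(1,z,\Psi_2)$ closest to $v$ in $L^2(K_2)$. Let $\mathcal N$ be the Neumann function of $K$, averaged in its first variable over the reflections in $y$ and $z$. Put
$$\mathcal R(\cdot,Y)=(1-\Pi)\mathcal N(\cdot,Y),\qquad\widetilde\Psi_4=(1-\Pi)\Psi_4 .$$

**Lemma 6.** For $Y\in\partial K$ and $R\ge2$,
$$\|\mathcal R(\cdot,Y)\|_R\le
\begin{cases}CR^4|Y|^{-5},&|Y|\ge4R,\\ CR^2|Y|^{-3},&|Y|\le4R.\end{cases}\tag{5}$$
Moreover, as $|Y|\to\infty$,
$$|Y|^5\,\mathcal R(\cdot,Y)-\frac1{2\alpha}P_4\Big(\frac{Y_z}{|Y|}\Big)\widetilde\Psi_4\longrightarrow0\quad\text{in }C^2_{\rm loc}(K).\tag{6}$$

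*Proof.* By (F2), $\|\mathcal N(\cdot,Y)\|_R\le C/R$. Since $|Y|\ge1$, this proves (5) for bounded $|Y|$.

Let $L=|Y|$ be large and put $v=L\mathcal N(\cdot,Y)$. Then $|v|\le C$ on $K_{L/2}$ and $[v]_{L/4}\le C$. Write
$$v=\sum_{k=0,2,4}a_kL^{-k}\Psi_k+w,\qquad M=\sum|a_k|,$$
with $w$ orthogonal to $\Psi_0,\Psi_2,\Psi_4$ on $K_2$. Fix $\beta\in(4,2\nu)$. Case B of Lemma 5 gives
$$[w]_R\le C(1+M)(R/L)^\beta\qquad(2\le R\le L/4).\tag{7}$$

Take $R=tL$ with $t$ small and fixed. The $Z_k$ are orthogonal, so for large $L$,
$$c_0t^4M\le\|v-w\|_{tL}\le C+C(1+M)t^\beta,$$
with $c_0>0$ and $C$ independent of $t$. Choosing $t$ small shows that $M\le C$.

We have $L\mathcal R(\cdot,Y)=a_4L^{-4}\widetilde\Psi_4+w$, which gives the first bound in (5). The second follows from $\|\Pi\mathcal N(\cdot,Y)\|_R\le C(L^{-1}+R^2L^{-3})$. By (7), it remains only to identify the limit of $a_4$.

Take a sequence with $Y/L\to e$ and $a_k\to\bar a_k$. By (F2), a subsequence of $v(L\,\cdot)$ converges to a function $V$ on $W$. This function is bounded near $0$ and infinity, and $\int_W\nabla V\cdot\nabla\phi=\phi(e)$ for test functions even in $y$ and $z$.

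Since $\int_{W\cap S^2}Z_4^2=2\alpha/9$, the $P_4$-coefficient $V_4(t)$ of $V$ on the sphere of radius $t$ satisfies
$$-(t^2V_4')'+20V_4=\frac9{2\alpha}P_4(e_z)\,\delta_1 .$$
Hence $V_4=(2\alpha)^{-1}P_4(e_z)\min(t^4,t^{-5})$. On the other hand, (7) gives $\|V-\sum\bar a_kZ_k\|_t\le Ct^\beta$ for small $t$. Therefore $\bar a_4=P_4(e_z)/(2\alpha)$. $\square$

Call $F(y,z)$ *admissible* if it is nonnegative, convex, globally Lipschitz, and even in each variable. Formally, moving the boundary to $x=h(y)+\delta F(y,z)$ changes the Neumann solution $-z^2/2$ by $\delta\psi$, where
$$\int_K\nabla\psi\cdot\nabla\phi=\int_{\mathbb R^2}zF_z\,\phi(h(y),y,z)\,dy\,dz\qquad(\phi\in C_c^\infty(\mathbb R^3)).\tag{8}$$
Convexity forces $zF_z\ge0$. The next proposition shows that this restriction still allows an interior maximum.

**Proposition 7.** There are an admissible $F$, a number $a^*$, and a solution $\psi_F\in H^1_{\rm loc}(\overline K)$ of (8) such that:

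- $\Pi\psi_F=0$ and $\|\psi_F\|_R=O(R^2\log R)$;
- the restriction of $\psi_F+a^*\Psi_2$ to $z=0$ has a nondegenerate local maximum in $D$.

*Proof.* Let $\sigma\ge0$ be a measure on $\partial K$, even in $y$ and $z$, with $\sigma(B_R)\le CR^3$ for $R\geq2$. Define
$$\psi[\sigma]=\int\mathcal R(\cdot,Y)\,d\sigma(Y).$$
Summing (5) over dyadic shells gives $\|\psi[\sigma]\|_R\le CR^2\log R$. The function $\psi[\sigma]$ is harmonic, has Neumann data $\sigma$, and satisfies $\Pi\psi[\sigma]=0$.

If such measures converge vaguely with a uniform constant $C$, their potentials converge in $C^2_{\rm loc}(K)$. Indeed, $\mathcal R(X,\cdot)$ is continuous on $\partial K$, and (5) controls the tails.

For admissible $F$, put $\psi_F=\psi[zF_z\,dy\,dz]$. The density is locally bounded, so $\psi_F\in H^1_{\rm loc}(\overline K)$. The closure $\mathcal C$ of the set of these functions in $C^2_{\rm loc}(K)$ is a convex cone. We exhibit two of its elements.

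*A source at the tip.* Take $F=\frac k2\max(|z|,k|y|)$. As $k\to\infty$,
$$zF_z\,dy\,dz=\tfrac k2|z|\,\mathbf 1_{\{k|y|<|z|\}}\,dy\,dz\longrightarrow\sigma_0=z^2\,\delta_0(dy)\,dz .$$
By (4), the harmonic function $\Gamma=G-\frac12z^2J$ has Neumann data $\frac\alpha2\sigma_0$. Thus $\frac\alpha2\psi[\sigma_0]-(1-\Pi)\Gamma$ has zero Neumann data.

This difference is in $H^1_{\rm loc}$ away from the line $\{o\}\times\mathbb R$. Near that line the boundary is flat, so the difference is smooth by reflection and Weyl's lemma. By Lemma 4 it vanishes. Hence $(1-\Pi)\Gamma\in\mathcal C$.

*A distant source.* Take $F=\max(kL,\,k|y|+|z|)$ with $L\geq1$. As $k\to\infty$, the data converge to $\sigma_L=|z|\mathbf 1_{\{|y|>L\}}\,dy\,dz$. On this set, $|Y|^2=r^2+z^2$ with $r=|y|/\sin(\alpha/2)$. The substitution $t=|Y|/r$ gives
$$\int_{\mathbb R}\frac{|z|\,P_4(z/|Y|)}{|Y|^5}\,dz=\frac2{r^3}\int_1^\infty\Big(t^{-4}-5t^{-6}+\frac{35}8t^{-8}\Big)dt=-\frac1{12r^3},$$
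while $\int_{\mathbb R}|z||Y|^{-5}dz=2/(3r^3)$. By (6), $L^2\psi[\sigma_L]$ converges to a negative multiple of $\widetilde\Psi_4$ as $L\to\infty$. Hence $-\widetilde\Psi_4\in\mathcal C$.

It follows that $(1-\Pi)\big(\Gamma-\frac13R_0^{-2}\Psi_4\big)\in\mathcal C$. On $z=0$ this function equals $G-8R_0^{-2}S$ modulo $\operatorname{span}(1,T)$. Adding a suitable $a^*\Psi_2$ gives, up to a constant, the function $g$ of Lemma 3. A nondegenerate local maximum persists under $C^2$ approximation, so some admissible $F$ has the required property. $\square$

## 5. Convex bodies with adjustable edge coefficients

Let $\mathbb B$ be the closed unit ball in $(\mathbb R^2)^{N+2}$, with points $p=(p_1,\dots,p_{N+2})$.

**Proposition 8.** Arbitrarily close to a cube, there is a continuous family of convex domains $\Omega^p=-\Omega^p$, $p\in\mathbb B$, with $\mu(\Omega^p)$ simple and with first eigenfunctions $u^p$ continuous in $p$. There are also a radius $s_0$, open wedges $W_1,\dots,W_{N+2}$ with angles in $(\pi/3,\pi/2)$, and points $X_i$ on their edges, all independent of $p$, such that:

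1. $\Omega^p\subset W_i$, and the two sets coincide in $B_{2s_0}(X_i)$.
2. The closure of $W_i\cap B_{2s_0}(X_i)$ lies in $W_j$ for $j\ne i$, and in $-W_j$ for every $j$.
3. The edge coefficients $(c_i,b_i,a_i)$ of $u^p$ at $X_i$ are, uniformly in $p$, as close as we wish to
$$(1,p_i)\ \ (i\le N),\qquad (p_i,1)\ \ (i=N+1),\qquad(p_i,-1)\ \ (i=N+2).\tag{9}$$
4. The orthonormal frames in which the $W_i$ take the form of §2 are as close to one another as we wish.

*Proof.* Let $Q=(-\pi/2,\pi/2)^2$, with coordinates $\xi=(\xi_1,\xi_2)$. Fix $\ell\in(1,\pi/2)$ close to $\pi/2$, and set
$$\Omega(\gamma)=\{(\xi,z):\xi\in Q,\ |z|<\ell(1+\gamma(\xi))\}.$$
The box $\Omega(0)$ has first eigenvalue $1$, with eigenspace spanned by $u_\pm=\sin\xi_1\pm\sin\xi_2$. Fix $0<z_1<\dots<z_{N+2}<\ell$ and the edge points $O_i=(\pi/2,\pi/2,z_i)$.

*Step 1: the linearized problem.* Let $\mathcal X$ be the space of polynomials $\chi(\xi)$ that are even under $\xi\mapsto-\xi$ and antisymmetric under $\xi_1\leftrightarrow\xi_2$. Put $q_\chi=\nabla\chi\cdot\nabla u_-$. For $\chi\in\mathcal X$, this belongs to the space $\mathcal Y\subset L^2(Q)$ of odd, swap-symmetric functions.

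These $q_\chi$ are dense in $\mathcal Y$. Suppose $f\in\mathcal Y$ is orthogonal to all of them. By symmetry and approximation, $\int fq_\chi=0$ for every $\chi\in C^1(\overline Q)$. The flow $\varphi_t$ of $\nabla u_-=(\cos\xi_1,-\cos\xi_2)$ preserves $\overline Q$, so $\int f\,(\chi\circ\varphi_t)$ is independent of $t$. Every point of $Q$ flows to a corner. Letting $t\to\infty$ gives $\int f\chi=0$ for all $\chi\in C_c^\infty(Q)$, so $f=0$.

Thus there is $\chi_*\in\mathcal X$ with $\int q_{\chi_*}u_+\ne0$. Also, the space $\mathcal X_0=\{\chi\in\mathcal X:q_\chi\perp u_+\}$ has dense image in $\mathcal Y_0=\{q\in\mathcal Y:q\perp u_+\}$.

For $q\in\mathcal Y_0$, let $v[q]\perp u_\pm$ solve $\Delta v+v=0$ in the box, with outward normal derivative $\ell q$ on the two lids and zero on the sides. Take
$$q=\sin j\xi_1+\sin j\xi_2,\qquad j\ge3\text{ odd}.$$
On the edge through the $O_i$, the function $v[q]$ is then a nonzero multiple of $\cosh(\sqrt{j^2-1}\,z)$.

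By comparing growth as $j\to\infty$, we see that no nontrivial combination of derivatives of orders $0,1,2$ at the points $z_i$ annihilates all these functions. The map
$$q\longmapsto\big(v,\ v_z,\ \tfrac12(v_{zz}+v)\big)(O_i),\qquad 1\le i\le N+2,\quad v=v[q],$$
therefore sends $\mathcal Y_0$ onto $\mathbb R^{3(N+2)}$. It is continuous, by reflection and interior estimates. By density, there is an affine map $p\mapsto\chi_p\in\mathcal X_0$ such that $q_{\chi_p}$ produces exactly the values (9).

*Step 2: bending the lids.* Let $\chi_0=-(\xi_1^2+\xi_1\xi_2+\xi_2^2)$. Fix $k>0$ so small that $\chi_0+k\chi_p$ is uniformly concave for $p\in\mathbb B$, and put
$$\gamma=\varepsilon(\chi_0+k\chi_p+\vartheta\chi_*).$$
Pull the Dirichlet and $L^2$ forms of $\Omega(\gamma)$ back to the box by rescaling $z$. Call the resulting forms $\mathfrak a_\gamma$ and $\mathfrak m_\gamma$.

We seek an eigenfunction $u_-+\varepsilon v$, with $v\perp u_\pm$, and an eigenvalue $\mu=1+\varepsilon\lambda$. By Green's formula for $u_-$, the equation is
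$$(\mathfrak a_\gamma-\mu\mathfrak m_\gamma)(v,\phi)-\lambda\,\mathfrak m_\gamma(u_-,\phi)=\ell\int_Qq_{\chi_0+k\chi_p+\vartheta\chi_*}\big(\phi(\cdot,\ell)+\phi(\cdot,-\ell)\big)$$
for all $\phi\in H^1(\Omega(0))$.

At $\varepsilon=0$ this equation is affine in $(v,\lambda,\vartheta)$. Its linear part is invertible, because $\lambda$ and $\vartheta$ adjust the two Fredholm conditions. The solution has
$$\vartheta=0,\qquad v=v_0+k\,v[q_{\chi_p}],\qquad\lambda=\lambda_-,$$
where $v_0$ is swap-antisymmetric and
$$\lambda_\pm=-\pi^{-2}\int_Qu_\pm\nabla\chi_0\cdot\nabla u_\pm=1\pm\frac8{\pi^2}.$$
The implicit function theorem gives solutions for small $\varepsilon>0$, continuously and uniformly in $p$. Since $\vartheta\to0$, the function $\gamma$ is concave. So $\Omega(\gamma)$ is convex and centrally symmetric.

The first-order splitting of the double eigenvalue [11] is given by the symmetric matrix
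$$-\pi^{-2}\int_Qu_a\nabla(\chi_0+k\chi_p)\cdot\nabla u_b,\qquad a,b\in\{-,+\}.$$
By parity and because $\chi_p\in\mathcal X_0$, this matrix is $\operatorname{diag}(\lambda_-,\lambda_+)$. As $\lambda_-<\lambda_+$, our eigenvalue is the first one and is simple.

Both $u_-$ and $v_0$ vanish on the edge through the $O_i$. In the original coordinates, $v$ solves $(\Delta+\mu)v=-\lambda u_-$, so it converges in $C^2$ near each $O_i$ as $\varepsilon\to0$. Normalize the eigenfunction by
$$\int_{B_1}u\,u_-=(\varepsilon k)^{-1}\int_{B_1}u_-^2,\tag{10}$$
where $B_1$ is centred at the centre of the box. By (2), its edge coefficients tend uniformly to (9). Fix a small $\varepsilon$. We use the normalization (10) on all later perturbations of these domains.

*Step 3: making the edges acute.* Use the coordinates
$$x=(\pi-\xi_1-\xi_2)/\sqrt2,\qquad y=(\xi_1-\xi_2)/\sqrt2 .$$
Near the $O_i$, the domain is $\{x>|y|\}$. For small $\eta>0$ let
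$$l_i(z)=2z_iz-z_i^2,\qquad W_i=\{x>(1+\eta)|y|+\eta\,l_i(z)\},\qquad X_i=(\eta z_i^2,0,z_i).$$
After a translation and a rotation by an angle $O(\eta)$, $W_i$ is the wedge of §2 with
$$\tau_i=\frac{1+\eta}{\sqrt{1+4\eta^2z_i^2}}\in(1,\sqrt3).$$
Put $\Omega^p=\Omega(\gamma)\cap\bigcap_i(W_i\cap-W_i)$, where the minus sign denotes reflection in the centre of the box.

Near $z_i$ we have $l_i>0$ and $l_i>l_j$ for $j\ne i$. This gives properties 1 and 2, with $s_0$ independent of $\eta$. Now let $\eta\to0$. Simplicity and property 3 follow from (F1) and the integral formulas for the edge coefficients, and property 4 is clear. $\square$

## 6. Proof of Theorem 1

Define $\Theta:\mathbb B\to(\mathbb R^2)^{N+2}$ by $\Theta_i=(b_i,a_i)$ for $i\le N$ and $\Theta_i=(c_i,b_i)$ for $i>N$. Choose the family in Proposition 8 so that
$$|\Theta(p)-p|\le\tfrac14,\qquad c_i\ge\tfrac12\ \ (i\le N),\qquad a_{N+1}\ge\tfrac12,\qquad a_{N+2}\le-\tfrac12 .\tag{11}$$

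### The cuts

For $i\le N$, take $F_i$ and $a_i^*$ from Proposition 7 for the angle of $W_i$. Fix exponents
$$2<\beta_1<2+\kappa<\beta_2<\min_i\nu_i,$$
and for small $\rho>0$ put $\delta=\rho^\kappa$. For $0\le t\le1$, define in the local coordinates at $X_i$
$$K_i^{\rho,t}=\rho\,\{x>h_i(y)+t\delta F_i(y,z)\}\subset W_i .$$
Then set
$$\Omega^{p,\rho,t}=\Omega^p\cap\bigcap_{i\le N}\big(K_i^{\rho,t}\cap-K_i^{\rho,t}\big).$$

These domains are convex, centrally symmetric and continuous in $(p,t)$. They tend to $\Omega^p$ uniformly as $\rho\to0$. For small $\rho$, their first eigenvalue $\mu$ is therefore simple. Let $u$ be the eigenfunction normalized by (10). By properties 1 and 2, the domain coincides in $B_{2s_0}(X_i)$ with $K_i^{\rho,t}$ if $i\le N$, and with $W_i$ if $i>N$.

Fix $i\le N$ and drop the index. The shear
$$\Phi(X)=(x+t\delta F(y,z),\,y,\,z)$$
preserves volume. Put $U(X)=u(\rho\Phi(X))$ on $K_L$, where $L=s/\rho$ and $s\le s_0$ will be fixed below. With $A=D\Phi^{-1}D\Phi^{-T}$ we have
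$$\int_KA\nabla U\cdot\nabla\phi=\mu\rho^2\int_KU\phi,\qquad |\mathrm{Id}-A|\le Ct\delta,\qquad(\mathrm{Id}-A)e_z=t\delta F_z\,e_x .$$

For small $\rho$ there is a unique decomposition
$$U=\hat c\,(1-\tfrac12\mu\rho^2z^2)+\hat b\,\rho z+\hat a\,\rho^2\Psi_2+w,\qquad\Pi w=0 .\tag{12}$$
By (F1), its coefficients are continuous in $(p,t)$. The remainder $w$ solves the equation of Lemma 5 with
$$E=(\mathrm{Id}-A)\nabla U,\qquad f=\mu\rho^2(U-\hat c).\tag{13}$$

**Lemma 9.** Consider a sequence with $\rho\to0$, $p\to\bar p$ and $t\hat b=0$. Then $(\hat c,\hat b,\hat a)$ converges to the edge coefficients of $u^{\bar p}$ at $X_i$. Moreover,
$$[w]_R\le C\omega(R)\quad(2\le R\le L),\qquad\text{where }\ \omega(R)=\delta\rho^2R^{\beta_1}+(\rho R)^{\beta_2}.$$

*Proof.* Let $M=1+|\hat c|+|\hat b|+|\hat a|$. Since $t\hat b=0$, the term $\hat b\rho z$ does not contribute to $E$. Hence, for $2\le R\le L$,
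$$R\|E\|_R\le C\delta\big([w]_R+M\rho^2R^2\big),\qquad R^2\|f\|_R\le C(\rho R)^2\big([w]_R+M\rho R\big).$$
Because $2<\beta_1<\beta_2<3$, their sum is at most $C(\delta+s^2)[w]_R+CM\omega(R)$.

The functions $u$ are bounded in $H^1$, so $[w]_L\le C_sM$. Also $\omega(L)\ge s^{\beta_2}$. Fix $s$ small enough that the term $C(\delta+s^2)[w]_R$ can be absorbed in Case A of Lemma 5. We obtain
$$[w]_R\le CM\omega(R).\tag{14}$$

For fixed $d\in(0,s)$ we have $\omega(d/\rho)\to d^{\beta_2}$, since $2+\kappa>\beta_1$. Also $\rho^2\Psi_2(\cdot/\rho)\to Z_2$. For small $d$, and then small $\rho$, (12) and (14) give
$$c_0d^2(M-1)\le\|U-w\|_{d/\rho}\le C_d+CMd^{\beta_2},$$
with $c_0>0$ and $C$ independent of $d$. Choosing $d$ small shows that $M$ is bounded.

Finally, $U(\cdot/\rho)\to u^{\bar p}$ in $L^2$. By (14), every limit point $(c,b,a)$ of the coefficients satisfies
$$\|u^{\bar p}-c(1-\tfrac12\mu z^2)-bz-aZ_2\|_d\le Cd^{\beta_2}\qquad(0<d<s),$$
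with $\mu=\mu(\Omega^{\bar p})$. Comparison with (3) identifies $(c,b,a)$. $\square$

### Choosing the parameter

Define a map $\Theta^{\rho,t}$ on $\mathbb B$ as follows. For $i\le N$, put
$$\Theta_i^{\rho,t}(p)=\big(\hat b_i,\ \hat a_i-t\delta\mu\,\hat c_i\,a_i^*\big).$$
For $i>N$, let $\Theta_i^{\rho,t}(p)$ be the pair of edge coefficients $(c,b)$ of $u$ at $X_i$. This map is continuous in $(p,t)$.

By Lemma 9 and (F1), $\Theta^{\rho,0}\to\Theta$ uniformly. By (11), $\Theta^{\rho,0}$ has Brouwer degree $1$ at the origin for small $\rho$.

For small $\rho$, no $\Theta^{\rho,t}$ vanishes on $\partial\mathbb B$. Indeed, at a zero all $\hat b_i$ vanish, so Lemma 9 applies. A sequence of boundary zeros with $\rho\to0$ would then produce a zero of $\Theta$ on $\partial\mathbb B$, contrary to (11).

By homotopy invariance there is $p_\rho\in\mathbb B$ with $\Theta^{\rho,1}(p_\rho)=0$. Pass to a sequence $\rho\to0$ along which $p_\rho$ converges. We show that $\Omega=\Omega^{p_\rho,\rho,1}$ satisfies (a) and (b) for small $\rho$.

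### Proof of (a)

Fix $i\le N$. By Lemma 9 and (11), $\hat c\ge\frac14$ for small $\rho$. Put $\tilde w=w/(\delta\rho^2\mu\hat c)$. Then
$$U=\hat c+\mu\hat c\rho^2\Big(-\tfrac12z^2+\delta\,(a^*\Psi_2+\tilde w)\Big),\qquad
[\tilde w]_R\le C\big(R^{\beta_1}+\rho^{\beta_2-2-\kappa}R^{\beta_2}\big).$$
Since $\beta_2>2+\kappa$, a subsequence of $\tilde w$ converges weakly in $H^1_{\rm loc}(\overline K)$ to a function $\psi$ with $[\psi]_R\le CR^{\beta_1}$ and $\Pi\psi=0$.

By (13), in $L^2_{\rm loc}(\overline K)$,
$$\frac{E}{\delta\rho^2\mu\hat c}\to-zF_z\,e_x,\qquad\frac{f}{\delta\rho^2\mu\hat c}=O(\rho^2/\delta)\to0 .$$
Integrating in $x$ shows that $\psi$ satisfies (8). By Lemma 4, $\psi=\psi_F$.

Now undo the shear and define $V$ by
$$u(\rho X)=\hat c+\mu\hat c\rho^2\big(-\tfrac12z^2+\delta V(X)\big).$$
The maps $\Phi$ preserve volume and tend locally uniformly to the identity. Hence $V\to\psi^*=\psi_F+a^*\Psi_2$ in $L^2_{\rm loc}(K)$. Moreover,
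$$\Delta V+\mu\rho^2V=\frac{\mu\rho^2z^2}{2\delta},$$
so the convergence holds in $C^2_{\rm loc}(K)$.

The critical points of $u(\rho\,\cdot)$ are the zeros of $(V_x,V_y,-z+\delta V_z)$. This map converges in $C^1_{\rm loc}$ to $(\psi^*_x,\psi^*_y,-z)$. The limit has a nondegenerate zero at the interior point given by Proposition 7. Thus $u(\rho\,\cdot)$ has a critical point nearby. Its Hessian is a positive multiple of
$$\begin{pmatrix}\delta\,(D^2_{x,y}\psi^*+o(1))&O(\delta)\\ O(\delta)&-1+O(\delta)\end{pmatrix},$$
which is negative definite for small $\delta$.

This gives an interior nondegenerate local maximum near each of $X_1,\dots,X_N$. Since $\mu$ is simple, $u$ is even or odd, and (10) shows that it is odd. The antipodal points are therefore nondegenerate local minima.

### Proof of (b)

At $X_{N+1}$ and $X_{N+2}$ the edge coefficients $c$ and $b$ of $u$ vanish. For small $\rho$, the two coefficients $a$ are nonzero and have opposite signs. Fix such a $\rho$. By (3) and interior estimates, in each of the two local frames,
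$$d^{-2}u(d\,\cdot)\to aZ_2\quad\text{in }C^1_{\rm loc}(W)\qquad(d\to0).$$

Fix three linearly independent points $Y_1,Y_2,Y_3$ in $\{Z_2=0,\ x>2|y|\}$. This set lies in every wedge under consideration. The unit vectors $n_j=\nabla Z_2(Y_j)/|\nabla Z_2(Y_j)|$ are linearly independent.

It follows that $u$ has six regular interior zeros at which $\nabla u/|\nabla u|$ is arbitrarily close to $n_1,n_2,n_3$ in the first frame and to $-n_1,-n_2,-n_3$ in the second. By property 4, we may assume the frames were chosen so close that the origin is interior to the convex hull of these six vectors. This proves (b).

### Stability

Simple eigenvalues, nondegenerate critical points and these six regular zeros persist under small convex perturbations, by (F1). Every symmetric convex body can be approximated by symmetric polytopes, and by smooth symmetric bodies of positive curvature [18]. This completes the proof of Theorem 1. $\square$

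### Proof of Corollary 2

Take $\Omega\times(-d,d)^{n-3}$ with $(\pi/2d)^2>\mu(\Omega)$. Its first eigenvalue is simple, and its eigenfunction is $u$, independent of the added variables. It has interior critical points, so (C) and (M) fail.

Suppose its nodal set were the intersection of the domain with a continuous graph in a direction $e$. By Courant's theorem there are exactly two nodal domains. They must be the parts of the domain above and below the graph. So $\partial_eu$ cannot take both signs on the nodal set.

By (b), the component of $e$ in $\mathbb R^3$ is then zero. But in that case the nodal set contains segments parallel to $e$, which is impossible for a graph. Hence (G) fails. $\square$
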